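\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\def\prf{\noindent{\bf Proof: }}
\def\qed{\hspace{.1in}{\bf QED}\medskip}
\def\RR{{\mathbb R}}
\def\P{{\mathsf P}}
\def\Q{{\mathsf Q}}
\def\E{{\mathsf E}}
\def\Ent{\mathsf{Ent}}
\def\eps{\varepsilon}
\def\cG{{\mathcal G}}
\def\id{\mathrm{id}}

\begin{document}

\title{Self-interacting diffusions beyond convergence:\\
Gaussian approximation for all times and SRB statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\large\bf Abstract}\end{center}
A self-interacting diffusion on a compact manifold moves in the potential
$h_t=V\mu_t$ created by its empirical measure $\mu_t$. Its fluctuations have
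been described when $\mu_t$ converges. We treat every smooth interaction $V$,
with no assumption of convergence or stability. We couple $h_t$ with the
solution of a closed equation driven by Gaussian noise so that, with probability
$1-O(T^{-\eta})$, the two differ by $O(t^{-1/2-\eta})$ for \emph{all} $t\ge T$.
An entropy inequality for the limiting statistics follows. For interactions of
finite rank we show that $h_t$ behaves like a Lebesgue typical orbit of a smooth
flow: it avoids every hyperbolic basic set that is not an attractor, and on a
hyperbolic attractor its statistics are given by the Sinai--Ruelle--Bowen
measure. On every compact manifold there is an interaction for which $\mu_t$ is
almost surely chaotic while the diffusion converges in law.

\section{Introduction}

\subsection*{Self-interacting diffusions}

Let $M$ be a compact connected Riemannian manifold of dimension $n\ge1$, without
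boundary, and let $V\in C^\infty(M\times M)$. We do not assume that $V$ is
symmetric. For a measure $\mu$ write $V\mu=\int V(\cdot,y)\mu(dy)$. Choose
smooth vector fields $e_1,\dots,e_N$ with $\sum_\alpha e_\alpha^2=\Delta$, and a
Brownian motion $B$ in $\RR^N$. The self-interacting diffusion of Bena\"im,
Ledoux and Raimond \cite{blr} solves
\begin{equation}\label{sid}
dX_t=\sum_\alpha e_\alpha(X_t)\circ dB^\alpha_t-\nabla h_t(X_t)\,dt,\qquad
h_t=V\mu_t,\qquad \mu_t=\frac1t\int_0^t\delta_{X_s}ds .
\end{equation}
The two basic questions are where $\mu_t$ goes and how it fluctuates on the way.
They are well understood when $\mu_t$ converges to a stable equilibrium. Here we
study both of them without assuming convergence.

\subsection*{Notation and background}

\paragraph{Standing notation.}
Let $\lambda$ be the normalised volume of $M$. For $h\in C^1(M)$ set
$$A_h=\tfrac12\Delta-\langle\nabla h,\nabla\,\cdot\,\rangle,\qquad
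\pi_h=\frac{e^{-2h}}{\lambda(e^{-2h})},\qquad \Pi(h)=\pi_h\lambda .$$
Thus $\Pi(h)$ is the invariant probability of $A_h$. Fix an integer $s>n/2+2$,
so that the Sobolev space $H^s(M)$ embeds in $C^2(M)$, and put
$v(y)=V(\cdot,y)$. Let $H$ be any closed subspace of $H^s(M)$ containing every
$v(y)$. Its norm is written $\|\cdot\|$, and $R=\max_y\|v(y)\|$. We say that $V$
has \emph{finite rank} if $H$ can be taken finite dimensional, and then we take
it so.

The potential satisfies
\begin{equation}\label{heq}
d(th_t)=v(X_t)\,dt .
\end{equation}
The pair $(X_t,h_t)$ is an inhomogeneous Markov process. It can be started at
any time $T\ge1$ from any point of $M\times H$, and $\|h_t\|\le R$ for $t\ge T$
if $\|h_T\|\le R$. Averaging (\ref{heq}) leads, in the time $\tau=\log t$, to the
vector field
$$F(h)=-h+b(h),\qquad b(h)=\int_M v\,d\Pi(h).$$
The derivatives of $b$ are cumulants under $\Pi(h)$, so each of them is bounded
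on $H$. Hence $F$ generates a smooth flow $(\Phi_\tau)_{\tau\in\RR}$. Its compact
invariant sets lie in the closed ball of radius $R$. We write $L$ for the set of
limit points of $h_t$ as $t\to\infty$, and
$$\nu_t=\frac1{\log t}\int_1^t\delta_{h_u}\frac{du}{u}$$
for the distribution of the potential in logarithmic time. The potential stays
in a compact subset of $H$, so $(\nu_t)$ is tight.

\paragraph{Earlier work.}
The general result on (\ref{sid}) reads as follows in this notation.

\begin{theorem}[\cite{blr}]\label{thblr}
Almost surely,
\begin{equation}\label{apt}
\lim_{t\to\infty}\ \sup_{0\le\tau\le\theta}\|h_{te^\tau}-\Phi_\tau(h_t)\|=0
\quad\hbox{for every }\theta>0,
\end{equation}
the set $L$ is compact, connected, invariant and chain recurrent, and
$\mu_t-\frac1t\int_0^t\Pi(h_u)du\to0$ weakly.
\end{theorem}

By the last assertion, $h$ determines the asymptotics of $\mu_t$. For symmetric
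$V$ the set $L$ consists of equilibria \cite{br3}. Convergence of $\mu_t$ was
used in \cite{br2} to obtain convergence in law of $X_t$. Our starting point is
the paper \cite{br4} of Bena\"im and Raimond. They assume that
$\mu_t\to\mu^*$ and that the linearised flow is sufficiently contracting, and
show that $\sqrt t(\mu_t-\mu^*)$ is asymptotically an Ornstein--Uhlenbeck
process in logarithmic time.

Convergence can fail for non-symmetric $V$: an example in \cite{blr} has a
periodic orbit as its limit set. For richer flows, Theorem \ref{thblr} leaves
much undecided, because a chaotic attractor contains infinitely many chain
recurrent sets and carries uncountably many ergodic measures. The theory of
stochastic approximation shows that limiting statistics are invariant measures
\cite{bs}. It provides shadowing orbits under conditions on the flow \cite{b}.
It also excludes unstable equilibria, unstable cycles and normally repelling
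invariant sets \cite{p,bh,b,rt}. To my knowledge it neither excludes a general
horseshoe nor selects an invariant measure. The selection of
Sinai--Ruelle--Bowen (SRB) measures by small \emph{stationary} noise is
classical \cite{k,y}, but it concerns stationary laws. Here one follows a single
trajectory, and the noise decays exponentially in the time of the flow.

\paragraph{Method.}
One cannot compare $h_t$ for all times with an approximation driven by the same
noise, since an unstable flow amplifies every error. Instead we let the
approximation drive the diffusion. The error then no longer feeds back into the
dynamics. It remains of order $t^{-1/2-\eta}$, which is square integrable, and
Girsanov's theorem removes it. The approximation is a smooth random flow, so
arguments about almost every initial condition become available.

The use of a drift correction of finite energy is borrowed from the method of
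asymptotic coupling, see \cite{hms}. The decomposition by a Poisson equation is
that of \cite{blr,br4}. Lemma \ref{block} uses the idea of Knight's theorem on
orthogonal martingales. Lemma \ref{entlem} adapts, to a sequence of maps of a
Hilbert space, a volume argument known for one diffeomorphism \cite{cce,cyz}.

\subsection*{Organisation of the paper}
Section \ref{secZ} defines the approximating process. Section \ref{secmain}
states the results and constructs chaotic examples. Section \ref{secproof}
contains the proofs. The appendix collects the deterministic facts that they use.

The letter $C$ denotes a finite constant which may change from line to line. It
may depend on $M$, $V$ and other fixed data, but never on the times $t$ and $T$.

\section{The process $Z$}\label{secZ}

\subsection{The Poisson equation}

\begin{lemma}\label{poisson}
There is a smooth map $h\mapsto U_h$ from $H$ to $H^s(M;H)$, bounded on bounded
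sets together with each of its derivatives, such that $-A_hU_h=v-b(h)$.
\end{lemma}

\prf The space $H^{s-2}(M)$ is an algebra. So
$\mathcal L_hu=-A_hu+\lambda(u)$ defines an operator from $H^s$ to $H^{s-2}$ which
is a continuous affine function of $h\in H^{s-1}$. It is a compact perturbation of
the invertible operator $\mathcal L_0$. If $\mathcal L_hu=0$, integration against
$\Pi(h)$ gives $\lambda(u)=0$. Then $A_hu=0$, so $u$ is constant, and $u=0$. Hence
$\mathcal L_h$ is invertible and its inverse is smooth in $h\in H^{s-1}$. Bounded
sets of $H^s$ are relatively compact in $H^{s-1}$, which gives the bounds. Take
$U_h=\mathcal L_h^{-1}v$, the operator acting on each coordinate in $H$.
Integration against $\Pi(h)$ gives $\lambda(U_h)=b(h)$. \qed

The diffusions with generators $A_h$, $\|h\|\le R+1$, have uniformly bounded
drifts, so they satisfy Doeblin's condition uniformly. Their transition kernels
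therefore obey
\begin{equation}\label{doeblin}
\sup_x\|P^h_t(x,\cdot)-\Pi(h)\|_{TV}\le Ce^{-t/C}.
\end{equation}

\subsection{The equation}

Let $\chi$ be a smooth function of $\|h\|^2$, equal to $1$ for $\|h\|\le R+1$ and
to $0$ for $\|h\|\ge R+2$. For $w\in L^2(\lambda;\RR^N)$ define
$$\sigma(h)w=\chi(h)\sum_\alpha\int_M e_\alpha U_h(y)\,\sqrt{\pi_h(y)}\,
w^\alpha(y)\,\lambda(dy)\ \in H .$$
By Lemma \ref{poisson} the kernel is a smooth function of $h$ with values in
$H^{s-1}(M;H^N)$, and all its derivatives are bounded. Thus $\sigma$ is bounded
and Lipschitz in the Hilbert--Schmidt norm, and for every $r$
\begin{equation}\label{sigmaCr}
\|\sigma(\cdot)w\|_{C^r(H)}\le C_r\|w\|_{H^{1-s}} .
\end{equation}
Note that white noise on $M$ belongs to $H^{1-s}$ almost surely.

Let $W$ be a cylindrical Brownian motion on $L^2(\lambda;\RR^N)$. Given $Z_T$
independent of $W$, we let $(Z_t)_{t\ge T}$ be the unique solution of
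\begin{equation}\label{sde}
d(tZ_t)=b(Z_t)\,dt+\sigma(Z_t)\,dW_t .
\end{equation}
In the time $\tau=\log t$ this reads
$dZ=F(Z)\,d\tau+e^{-\tau/2}\sigma(Z)\,d\widetilde W$, with another cylindrical
Brownian motion $\widetilde W$. The diffusion $X$ no longer appears.
Linearising at an equilibrium and rescaling by $e^{\tau/2}$ gives, up to the
normalisation of $V$, the Ornstein--Uhlenbeck equation of \cite{br4}.

\section{Main results}\label{secmain}

\subsection{Approximation for all times}

Throughout, $\eta=1/(12n+24)$. This value has not been optimised.

\begin{theorem}\label{thA}
For every smooth $V$ there is a constant $C$ with the following property. For
every $T\ge1$, the process $X$ can be coupled with a solution $Z$ of (\ref{sde}),
where $Z_T$ has the law of $h_T$, so that
$$\P\Big(Z_T=h_T\ \hbox{ and }\ \|h_t-Z_t\|\le Ct^{-1/2-\eta}
\ \hbox{ for all }t\ge T\Big)\ge1-CT^{-\eta}.$$
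\end{theorem}

The error is of smaller order than the central limit scale $t^{-1/2}$, and it
stays so for ever, however unstable the flow may be. The coupling is not
adapted.

\subsection{An entropy inequality}

\begin{hypothesis}\label{hypdom}
$K$ is a compact invariant set with a \emph{dominated splitting}. That is,
$H=E^-_x\oplus E^+_x$ for $x\in K$, the projections are norm continuous in $x$,
both bundles are invariant under $D\Phi_\tau$, the space $E^+_x$ has finite
dimension $p\ge1$, and there is an integer $\theta\ge1$ such that
$$\|D\Phi_\theta(x)w^-\|\le\tfrac12\|D\Phi_\theta(x)w^+\|$$
for all $x\in K$ and all unit vectors $w^\pm\in E_x^\pm$.
\end{hypothesis}

Let $J_\tau(x)$ be the factor by which $D\Phi_\tau(x)$ multiplies volume in
$E_x^+$. Let $\Ent(\nu)$ be the Kolmogorov--Sinai entropy of $\Phi_1$ for an
invariant probability $\nu$.

\begin{theorem}\label{thB}
Let $V$ be smooth and assume Hypothesis \ref{hypdom}. Almost surely on
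$\{L\subset K\}$, every limit point $\nu$ of $(\nu_t)$ is invariant and
satisfies
$$\Ent(\nu)\ge\int\log J_1\,d\nu .$$
In particular $\P(L\subset K)=0$ if no invariant probability on $K$ satisfies
this inequality.
\end{theorem}

No nondegeneracy of the noise is assumed. As a first illustration,
$D\Phi_\tau-e^{-\tau}\id$ is compact, so a linearly unstable equilibrium or
periodic orbit satisfies Hypothesis \ref{hypdom} with $E^+$ its unstable bundle.
Its entropy is zero, and it is therefore avoided, whatever $V$ is.

\subsection{Lebesgue typical orbits and SRB measures}

Now let $V$ have finite rank. A \emph{$C^r$ extension} of $F$ is a vector field
on $H\times\RR$ of the form
$$\widehat F(z,u)=\big(F(z)+G(z,u),\,-\kappa u\big),$$
where $\kappa>0$ and $G$ is a compactly supported $C^r$ function vanishing for
$u\le0$. It adds one contracting direction to $F$, and it coincides with $F$ on
$H\times\{0\}$.

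\begin{theorem}\label{thC}
Let $V$ have finite rank and let $r\ge2$. For every $T\ge1$, the process $X$ can
be coupled with a random $C^r$ extension $\widehat F$ and a random point
$\zeta\in H$ such that:
\begin{description}
\item[(i)] $\zeta$ has a density and is independent of $\widehat F$;
\item[(ii)] the orbit $(z_\tau,u_\tau)$ of $\widehat F$ started from $(\zeta,1)$
satisfies
$$\P\Big(\|h_t-z_{\log(t/T)}\|\le Ct^{-1/12}\ \hbox{ for all }t\ge T\Big)
\ge1-CT^{-\eta}.$$
\end{description}
\end{theorem}

This is a transfer principle. Consider a property of trajectories that is not
affected by time shifts or by exponentially small errors. If it holds for
Lebesgue almost every orbit of every extension, it holds almost surely for
$\tau\mapsto h_{e^\tau}$. We apply it to hyperbolic sets.

A \emph{basic set} is either a hyperbolic equilibrium, or a compact invariant
set without equilibria that is hyperbolic, transitive and locally maximal. It is
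an \emph{attractor} if it attracts one of its neighbourhoods uniformly. An
attractor $K$ carries an SRB measure $\nu_K$, see Section \ref{sechyp}.

\begin{theorem}\label{thD}
Let $V$ have finite rank and let $K$ be a basic set of $\Phi$.
\begin{description}
\item[(i)] $\P(L\subset K)>0$ if and only if $K$ is an attractor.
\item[(ii)] Let $K$ be an attractor, and let $\Gamma\subset K$ be an invariant
Borel set with $\nu_K(\Gamma)=1$. Almost surely on $\{L\subset K\}$ there is a
point $y\in\Gamma$ such that $\|h_{e^\tau}-\Phi_\tau(y)\|\to0$ exponentially
fast. In particular, almost surely on this event, $L=K$ and $\nu_t\to\nu_K$.
\item[(iii)] If the attractor $K$ is topologically mixing, the conditional law of
$h_t$ given $\{L\subset K\}$ converges weakly to $\nu_K$.
\end{description}
\end{theorem}

\begin{corollary}\label{axiomA}
Suppose that $V$ has finite rank and that the chain recurrent set of $\Phi$ is a
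finite disjoint union of basic sets (Axiom A without cycles). Then almost surely
$L$ is an attractor and $\nu_t$ converges to its SRB measure. Every attractor
occurs with positive probability.
\end{corollary}

\prf By Theorem \ref{thblr}, $L$ lies in one basic set. Apply Theorem \ref{thD}.
\qed

Part (ii) also gives the rate of convergence in the chaotic regime. Let $g$ be
H\"older continuous on $H$ with $\nu_Kg=0$, and let $\varsigma^2$ be the
asymptotic variance of $\int_0^\tau g\circ\Phi_u\,du$ under $\nu_K$. The points
that obey the law of the iterated logarithm form an invariant set of full measure
\cite{dp,mt}. Taking this set as $\Gamma$ we obtain, almost surely on
$\{L\subset K\}$,
$$\limsup_{t\to\infty}\ \sqrt{\frac{\log t}{2\log\log\log t}}\ \ \nu_tg=\varsigma .$$

\begin{remark}{\rm
Theorems \ref{thC} and \ref{thD} are proved only in finite rank. For general $V$
we obtain Theorems \ref{thA} and \ref{thB}. On a finite dimensional hyperbolic
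attractor, with $E^+$ the unstable bundle, the inequality of Theorem \ref{thB}
characterises the SRB measure.}
\end{remark}

\subsection{Examples}

Essentially every finite dimensional flow occurs, on every manifold.

\begin{proposition}\label{realise}
Let $F_0$ be a $C^1$ vector field on $\RR^d$ with $F_0(m)=-m$ outside a compact
set, and let $\eps>0$. There are a smooth $V$ of finite rank on $M$ and a linear
identification of $H$ with $\RR^d$ such that $\|F-F_0\|_{C^1(\RR^d)}\le\eps$.
\end{proposition}

\prf Choose a smooth curve $\gamma:[-1,1]\to\RR^d$ which passes through all the
basis vectors and their opposites, and such that
$$\gamma(x)=(e^{-1/x},e^{-1/x^2},\dots,e^{-1/x^d})\qquad\hbox{for }x>0 .$$
We claim that if $\Theta\not\equiv0$ is holomorphic near $0\in\mathbb C^d$, then
$|\Theta(\gamma(x))|\ge\exp(-kx^{-d})$ for some $k$ and all small $x>0$. This
follows by induction on $d$, starting from the constants. Indeed, write
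$\Theta=z_d^j(\Theta_0+z_d\Theta_1)$, where $\Theta_0\not\equiv0$ does not depend
on $z_d$. Along the curve, $z_d$ is negligible compared with $\Theta_0$.

Let $\phi:M\to[-1,1]$ be smooth and onto, and put $a=\gamma\circ\phi$. The
coordinates of $a$ are linearly independent. Let $H$ be their span, identified
with $\RR^d$ through $h=m\cdot a$. For $V(x,y)=a(x)\cdot c(y)$ with
$c\in C^\infty(M;\RR^d)$, we have
$$F(m)=-m+\int_Mc(y)\frac{e^{-2m\cdot a(y)}}{\mathcal Z(m)}\lambda(dy),\qquad
\mathcal Z(m)=\lambda(e^{-2m\cdot a}).$$
By the choice of $\gamma$ there is $\varrho>0$ with
$\mathcal Z(m)\ge\varrho e^{3\varrho|m|}$. Also
$|\nabla\mathcal Z|\le C\mathcal Z$. Let $\mathcal O=\{y:|a(y)|<\varrho\}$. For
scalar $c\in C_c^\infty(\mathcal O)$ the integral above belongs to the space
$C^1_0(\RR^d)$ of functions that vanish at infinity with their gradient. It
suffices to prove that these integrals are dense in $C_0^1(\RR^d)$.

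Let $\ell$ be a continuous linear form which annihilates them. The function
$\Theta(z)=\ell(m\mapsto e^{-2m\cdot z}/\mathcal Z(m))$ is holomorphic for
$|\mathrm{Re}\,z|<\varrho$ and vanishes on $a(\mathcal O)$. By the claim it
vanishes identically. For imaginary $z$ it is the Fourier transform of the
tempered distribution $\ell/\mathcal Z$. Hence $\ell=0$, and the Hahn--Banach
theorem concludes. \qed

\begin{theorem}\label{chaos}
On every $M$, including the circle, there is a smooth interaction $V$ with the
following properties. Almost surely $\mu_t$ does not converge, $L$ is a fixed set
homeomorphic to a closed three dimensional manifold, and $\nu_t$ converges to a
fixed measure $\nu$ of positive entropy. Moreover $h_t$ converges in law to
$\nu$, and $X_t$ converges in law to $\int\Pi(h)\,\nu(dh)$.
\end{theorem}

\prf Embed in $\RR^7$ the unit tangent bundle $S$ of a closed orientable
hyperbolic surface. Choose a smooth function $f$ equal to
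$\frac12\mathrm{dist}(\cdot,S)^2$ near $S$ and to $\frac12|m|^2$ near infinity,
whose other critical points are nondegenerate. We may arrange that none of these
is a local minimum, since critical points of index $0$ can be cancelled on a
connected cobordism with nonempty lower boundary \cite[Theorem 8.1]{mi}. Lift the
geodesic vector field to a thin tube around $S$ by the normal connection, so that
it preserves $f$, and cut it off. Let $F_0$ be the sum of this field and
$-\nabla f$.

The chain recurrent set of $F_0$ consists of the hyperbolic attractor $S$ and
finitely many unstable hyperbolic equilibria. Take $F$ from Proposition
\ref{realise} with $\eps$ small. By the $\Omega$-stability theorem \cite{fh}, the
chain recurrent set of $F$ has the same form, and its only attractor $K$ is orbit
equivalent to the geodesic flow. A basic set that is not mixing is a suspension
\cite{fh}, whereas the geodesic flow has no global section. So $K$ is mixing.
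Corollary \ref{axiomA} and Theorem \ref{thD}(iii) give all the assertions about
$h$ with $\nu=\nu_K$. The entropy is positive by (\ref{pesin}) below.

Finally, freezing the potential on $[t-t^{1/3},t]$ changes the drift by
$O(t^{-2/3})$. By Girsanov's theorem and (\ref{doeblin}), the law of $X_t$ is
$\E[\Pi(h_{t-t^{1/3}})]+o(1)$ in total variation. This proves the last assertion.
\qed

\section{Proof of the main results}\label{secproof}

We may assume throughout that $T$ is large. Put
$$t_0=T,\qquad \delta_k=t_k^{1/3},\qquad t_{k+1}=t_k+\delta_k,\qquad
\xi_k=W_{t_{k+1}}-W_{t_k}.$$
By (\ref{heq}),
\begin{equation}\label{hmove}
\|h_t-h_{t_k}\|\le2Rt_k^{-2/3}\qquad\hbox{for }t_k\le t\le t_{k+1}.
\end{equation}

\subsection{Two models}

We use two sequences $(Z_k)$. In the \emph{continuous model}, $Z_k$ is the value
at time $t_k$ of a solution of (\ref{sde}). In the \emph{discrete model},
$Z_{k+1}=\psi_k(Z_k)$ with
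$$\psi_k(z)=\frac{t_kz+\delta_kb(z)+\sigma(z)\xi_k}{t_{k+1}} .$$
Both satisfy
\begin{equation}\label{model}
t_{k+1}Z_{k+1}=t_kZ_k+\delta_kb(Z_k)+\sigma(Z_k)\xi_k+\rho_k,
\end{equation}
with $\rho_k=0$ in the discrete model. Write $\E_k$ for conditional expectation
given the past at time $t_k$. On $\{\|Z_k\|\le R+1\}$ we have
\begin{equation}\label{remainder}
\E_k\|Z_{k+1}-Z_k\|^2\le C(\delta_k/t_k)^2,\qquad
\E_k\|\rho_k\|^2\le C(\delta_k^2/t_k)^2 .
\end{equation}
This is clear in the discrete model. In the continuous model, $b$ and $\sigma$
are bounded, so the Burkholder--Davis--Gundy inequality gives
\begin{equation}\label{Zmove}
\E_k\sup_{t_k\le t\le t_{k+1}}\|Z_t-Z_k\|^8\le C(\delta_k/t_k)^8 .
\end{equation}
Then (\ref{remainder}) follows because $b$ and $\sigma$ are Lipschitz.

\begin{proposition}\label{coupling}
Let $(X_T,h_T,\zeta)$ be a random element of $M\times H\times H$ with
$\|h_T\|\le R$ and $\|\zeta-h_T\|\le1/T$. Consider the self-interacting diffusion
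started at time $T$ from one copy of this triple. Consider also either model,
started at $Z_0=\zeta$ from a second copy and driven by a noise $W$ independent
of that copy. The two can be coupled so that, with probability at least
$1-CT^{-\eta}$, the two copies agree and
\begin{equation}\label{close}
\|h_{t_k}-Z_k\|\le t_k^{-1/2-\eta}\qquad\hbox{for all }k\ge0 .
\end{equation}
\end{proposition}

By the Markov property this applies to the process (\ref{sid}) started at time
$0$. The proof occupies the next two subsections.

\subsection{Construction of the noise on one block}

\begin{lemma}\label{block}
Let $\|z\|\le R+1$ and $\delta\ge1$. Let $Y$ solve
$dY=\sum_\alpha e_\alpha(Y)\circ dB^\alpha-\nabla z(Y)dt$ on $[0,\delta]$, from any
starting point. From $(Y,B)$ and independent auxiliary variables one can
construct a cylindrical Brownian motion $W$ on $[0,\delta]$ such that
$$D=\sum_\alpha\int_0^\delta e_\alpha U_z(Y_t)\,dB^\alpha_t-\sigma(z)W_\delta$$
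satisfies $\E D=0$ and $\E\|D\|^2\le C\delta^{1-1/(n+2)}$.
\end{lemma}

\prf Let $\ell=\delta^{-1/(2n+4)}$. Partition $M$ into at most $C\ell^{-n}$ Borel
sets $M_j$ of positive measure and of diameter at most $\ell$. Put
$$p_j=\Pi(z)(M_j),\qquad O_j(t)=\int_0^t1_{M_j}(Y_u)du,\qquad
S_j=\delta\wedge\inf\{t:O_j(t)\ge p_j\delta\}.$$
By (\ref{doeblin}) and a second moment computation,
$\E|O_j(\delta)-p_j\delta|\le C\sqrt\delta$. With independent standard Gaussian
vectors $g_j$ in $\RR^N$, define
$$m_j=\int_0^{S_j}1_{M_j}(Y)\,dB,\qquad
\beta_j=m_j+\big(p_j\delta-O_j(S_j)\big)^{1/2}g_j .$$
The martingales which define the $m_j$ are orthogonal and have bounded brackets.
Integrating first over the $g_j$, we find for $\omega_j\in\RR^N$
$$\E\,e^{i\sum\omega_j\cdot\beta_j}
=\E\Big[e^{i\sum\omega_j\cdot m_j+\frac12\sum|\omega_j|^2O_j(S_j)}\Big]
e^{-\frac12\sum|\omega_j|^2p_j\delta}=e^{-\frac12\sum|\omega_j|^2p_j\delta}.$$
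So the $\beta_j$ are independent centred Gaussian vectors with covariances
$p_j\delta I$.

The functions $f_j=\sqrt{\pi_z}\,1_{M_j}$ are orthogonal in $L^2(\lambda)$, with
squared norms $p_j$. Take an independent cylindrical Brownian motion $W'$ and set
$$W_t=W'_t+\frac t\delta\sum_j\frac{f_j}{p_j}
\big(\beta_j-\langle W'_\delta,f_j\rangle\big).$$
This replaces the endpoints of finitely many coordinates of $W'$ by independent
variables with the same joint law. Hence $W$ is a cylindrical Brownian motion, and
$\langle W_\delta,f_j\rangle=\beta_j$.

Both terms of $D$ are centred. The function $\phi=(e_\alpha U_z)_\alpha$ is bounded
and Lipschitz, uniformly in $z$. Replacing it on each $M_j$ by its value at a point
$y_j\in M_j$ changes each term by a variable of second moment at most
$C\ell^2\delta$. What remains is
$$\sum_j\phi(y_j)\cdot\Big(\int_{S_j}^\delta1_{M_j}(Y)\,dB
-\big(p_j\delta-O_j(S_j)\big)^{1/2}g_j\Big).$$
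The vectors in parentheses have orthogonal coordinates, also for different $j$.
Each coordinate of the $j$th vector has variance $\E|O_j(\delta)-p_j\delta|$.
Therefore $\E\|D\|^2\le C(\ell^2\delta+\ell^{-n}\sqrt\delta)$, which is the
stated bound. \qed

\subsection{Proof of Proposition \ref{coupling} and Theorem \ref{thA}}

\paragraph{Step 1: a diffusion driven by the model.}
We construct $W$, the model $(Z_k)$ and an auxiliary diffusion $Y$ block by block,
starting from $Y_T=X_T$ and $Z_0=\zeta$. Set
$$\tilde h_t=\frac1t\Big(Th_T+\int_T^tv(Y_u)du\Big),\qquad
\Lambda_k=t_k(\tilde h_{t_k}-Z_k).$$
Then $\|\tilde h_t\|\le R$ and $\|\Lambda_0\|\le1$. Let $k^*$ be the first $k$ for
which $\|\Lambda_k\|>t_k^{1/2-\eta}$. For $k<k^*$ we have $\|Z_k\|\le R+1$. In
that case, let $Y$ move on $[t_k,t_{k+1}]$ with drift $-\nabla Z_k$ and noise $B$.
Construct the increments of $W$ on this block by Lemma \ref{block} with $z=Z_k$,
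and use them to compute $Z_{k+1}$. After time $t_{k^*}$, let $Y$ have drift
$-\nabla\tilde h_t$, and take independent increments for $W$.

Let $\cG_t$ be generated by the initial triple, by $B$ up to time $t$, and by the
auxiliary variables of the blocks completed by time $t$. Then $B$ is a
$(\cG_t)$-Brownian motion. The increments of $W$ on block $k$ are independent of
$\cG_{t_k}$ and measurable for $\cG_{t_{k+1}}$. Thus $W$ is a cylindrical Brownian
motion independent of the initial triple, and $(Z_k)$ has the required law.

\paragraph{Step 2: the error.}
Write $U_k$ for $U_{Z_k}$, and let $D_k$ be the variable of Lemma \ref{block} for
block $k$. It\^o's formula, Lemma \ref{poisson} and (\ref{model}) give, for
$k<k^*$,
$$\Lambda_{k+1}-\Lambda_k=U_k(Y_{t_k})-U_k(Y_{t_{k+1}})+D_k-\rho_k .$$
No term here involves $\Lambda_k$, and this is the purpose of the construction.

After summation by parts, the terms in $U$ contribute at most
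$C+C\sum\|Z_{k+1}-Z_k\|$. The $D_k$ are martingale differences, and
$\delta_k^{-1/(n+2)}=t_k^{-4\eta}$. By (\ref{remainder}) and Doob's inequality,
for $t\ge T$,
\begin{align*}
\Big(\E\max_{k\le k^*,\ t_k\le t}\|\Lambda_k\|^2\Big)^{1/2}
&\le C+C\sum_{t_k\le t}\frac{\delta_k^2}{t_k}
+C\Big(\sum_{t_k\le t}\delta_kt_k^{-4\eta}\Big)^{1/2}\\
&\le Ct^{1/3}+Ct^{1/2-2\eta}\ \le\ Ct^{1/2-2\eta}.
\end{align*}
Hence $\P(2^jT\le t_{k^*}<2^{j+1}T)\le C(2^jT)^{-2\eta}$. Summing over $j$ gives
\begin{equation}\label{kstar}
\P(k^*<\infty)\le CT^{-2\eta}.
\end{equation}

\paragraph{Step 3: change of measure.}
Put $u_t=\nabla(\tilde h_t-Z_k)(Y_t)$ for $t\in[t_k,t_{k+1})$ with $k<k^*$, and
$u_t=0$ for $t\ge t_{k^*}$. The process $u$ is adapted. By the definition of $k^*$
and the bound (\ref{hmove}) for $\tilde h$, we have $|u_t|\le Ct^{-1/2-\eta}$. So,
surely,
$$\int_T^\infty|u_t|^2dt\le CT^{-2\eta}.$$
Let $\tilde B^\alpha=B^\alpha+\int\langle u_t,e_\alpha(Y_t)\rangle dt$. Since
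$\sum_\alpha\langle u,e_\alpha\rangle e_\alpha=u$, we have
$$dY_t=\sum_\alpha e_\alpha(Y_t)\circ d\tilde B^\alpha_t-\nabla\tilde h_t(Y_t)\,dt .$$
By Girsanov's theorem there is a probability $\Q$, equal to $\P$ on $\cG_T$, under
which $\tilde B$ is a Brownian motion, and $\|\Q-\P\|_{TV}\le CT^{-\eta}$. Under
$\Q$, the pair $(Y,\tilde h)$ is the self-interacting diffusion.

Take a maximal coupling of $\P$ and $\Q$. Read the model from the first sample,
and read $(X,h)=(Y,\tilde h)$ from the second. The two samples coincide with
probability at least $1-CT^{-\eta}$. Together with (\ref{kstar}), this proves
Proposition \ref{coupling}.

For Theorem \ref{thA}, use the continuous model with $\zeta=h_T$. By
(\ref{Zmove}), the probability that some block with $\|Z_k\|\le R+1$ has
$\sup_{[t_k,t_{k+1}]}\|Z_t-Z_k\|>t_k^{-1/2-\eta}$ is at most
$$C\sum_kt_k^{-4/3+8\eta}\le CT^{-2/3+8\eta}\le CT^{-\eta}.$$
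Combine this with (\ref{hmove}) and (\ref{close}). \qed

\subsection{The discrete model as a smooth random flow}

Let $\Omega_T$ be the event that $\|\xi_k\|_{H^{1-s}}\le\delta_k^{3/4}$ for all
$k$. The variables $\delta_k^{-1/2}\|\xi_k\|_{H^{1-s}}$ have a common law with
finite moments of all orders. So $\P(\Omega_T)\ge1-C/T$.

Given an integer $\theta\ge1$, let $k_i$ be the first index with
$t_{k_i}\ge Te^{i\theta}$, and let
$$\Psi_i=\psi_{k_{i+1}-1}\circ\cdots\circ\psi_{k_i}.$$
These maps depend only on $W$.

\begin{lemma}\label{flow}
Fix $r$, $\theta$ and a ball $\mathcal B\subset H$. On $\Omega_T$, whenever
$t_k\le t_l\le2e^\theta t_k$,
$$\|\psi_{l-1}\circ\cdots\circ\psi_k-\Phi_{\log(t_l/t_k)}\|_{C^r(\mathcal B)}
\le Ct_k^{-1/12}.$$
In particular
$\|\Psi_i-\Phi_\theta\|_{C^r(\mathcal B)}\le C(Te^{i\theta})^{-1/12}$.
\end{lemma}

\prf We have $\psi_k=\id+\gamma_k(F+R_k)$, with $\gamma_k=\delta_k/t_{k+1}$ and
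$R_k=\sigma(\cdot)\xi_k/\delta_k$. By (\ref{sigmaCr}),
$\|R_k\|_{C^r}\le Ct_k^{-1/12}$ on $\Omega_T$. Also
$\gamma_k=\log(t_{k+1}/t_k)+O(\gamma_k^2)$ and $\gamma_k\le t_k^{-2/3}$. Thus the
compositions and their derivatives up to order $r$ form the Euler scheme for $F$
and its variational equations, with a vector field perturbed by $O(t_k^{-1/12})$.
The time interval is bounded and so are the derivatives of $F$. The discrete
Gronwall inequality gives the first bound. The second follows since
$\log(t_{k_{i+1}}/t_{k_i})=\theta+O(t_{k_i}^{-2/3})$. \qed

\subsection{Proof of Theorem \ref{thB}}

Fix $\eps>0$. Take $\theta$ from Hypothesis \ref{hypdom}, and take the balls
$O_a=B(x_a,\rho)$, with union $O$, from Lemma \ref{entlem}. Choose $\rho'>0$ such
that $O$ contains the $2\rho'$-neighbourhood of $K$. Let $\mathcal E_T$ be the
event that
\begin{itemize}
\item $L\subset K$ and $\mathrm{dist}(h_t,K)<\rho'$ for all $t\ge T$, and
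\item some limit point $\nu$ of $(\nu_t)$ is not invariant or has
$\Ent(\nu)<\nu(\log J_1)-3\eps$.
\end{itemize}
These events increase with $T$. It suffices to prove that $\P(\mathcal E_T)\to0$.

If $h_T\in O$, let $a$ be the first index with $h_T\in O_a$, and let $\zeta$ be
uniform on the ball of radius $1/T$ around $h_T$ in the affine space
$h_T+E^+_{x_a}$. Otherwise put $\zeta=h_T$. Use the discrete model, and let
$z_i=Z_{k_i}$, so that $z_{i+1}=\Psi_i(z_i)$.

For large $T$, Lemma \ref{flow} shows that on $\Omega_T$ the maps $\Psi_i$ satisfy
the assumptions of Lemma \ref{entlem}. They are independent of $(h_T,\zeta)$. By
Fubini's theorem, the conclusion of Lemma \ref{entlem} holds for $(z_i)$ almost
surely on $\Omega_T$.

Now couple as in Proposition \ref{coupling}. Suppose that the coupling succeeds,
that $\Omega_T$ holds, and that the first condition of $\mathcal E_T$ holds. Then
$(z_i)$ stays in $O$ and $z_i-h_{Te^{i\theta}}\to0$. Let $\nu$ be a limit point of
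$(\nu_t)$. By (\ref{apt}), after extracting a subsequence,
$$\nu=\frac1\theta\int_0^\theta(\Phi_u)_*\nu'\,du ,$$
where $\nu'$ is a limit point of the empirical measures of $(z_i)$. By Lemma
\ref{entlem}, $\nu'$ is invariant under $\Phi_\theta$, and its entropy for this
map is at least $\nu'(\log J_\theta)-3\eps$. In particular $\nu$ is invariant
under the flow.

The measures $(\Phi_u)_*\nu'$ all have the same entropy for $\Phi_\theta$. The
entropy of an average of invariant measures is the average of their entropies, by
Jacobs' theorem \cite[Theorem 8.4]{w}. So the entropy of $\nu'$ for $\Phi_\theta$
equals $\theta\,\Ent(\nu)$. The chain rule gives
$$\log J_\theta\circ\Phi_u-\log J_\theta=\log J_u\circ\Phi_\theta-\log J_u ,$$
whence $\nu'(\log J_\theta)=\nu(\log J_\theta)=\theta\,\nu(\log J_1)$. Thus
$\Ent(\nu)\ge\nu(\log J_1)-3\eps$, and $\mathcal E_T$ does not occur. We conclude
that $\P(\mathcal E_T)\le CT^{-\eta}$. \qed

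\subsection{Proof of Theorem \ref{thC}}

Let $\zeta$ be uniform on the ball of radius $1/T$ around $h_T$ in $H$. Use the
discrete model with $\theta=1$. Outside $\Omega_T$ put $G=0$. On $\Omega_T$ put
$$d_i=\chi\cdot(\Phi_{-1}\circ\Psi_i-\id).$$
These smooth maps are supported in a fixed ball, and by Lemma \ref{flow}
$\|d_i\|_{C^r}\le C(Te^i)^{-1/12}\le1/2$.

Let $\beta:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. For
$\tau\in[i,i+1]$ consider the diffeomorphisms
$$f_\tau=\Phi_{\tau-i}\circ\big(\id+\beta(\tau-i)d_i\big).$$
Their velocity field is $(\partial_\tau f_\tau)\circ f_\tau^{-1}=F+G_\tau$. The
field $G_\tau$ is supported in a fixed ball and vanishes for $\tau$ near the
integers. Its derivatives in $(\tau,z)$ up to order $r$ are $O(e^{-\tau/12})$.

Let $\kappa=1/(12(r+1))$, and define
$$G(z,u)=G_{-(\log u)/\kappa}(z)\quad\hbox{for }0<u\le1,\qquad
G(z,u)=0\quad\hbox{otherwise}.$$
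The derivatives of $G$ up to order $r$ are $O(u^{1/(12\kappa)-r})=O(u)$ as
$u\downarrow0$. So $G$ defines a $C^r$ extension. It depends only on $W$, which
proves (i).

The orbit of $(\zeta,1)$ has $u_\tau=e^{-\kappa\tau}$ and $z_\tau=f_\tau(z_i)$ for
$\tau\in[i,i+1]$. Suppose that $\Omega_T$ and (\ref{close}) hold. Then
$\|Z_k\|\le R+1$ for all $k$, so $\chi(Z_k)=1$, and by induction $z_i=Z_{k_i}$.
For $t=Te^\tau$ with $\tau\in[i,i+1]$, both $z_\tau$ and $h_t$ are within
$Ct^{-1/12}$ of $\Phi_{\tau-i}(Z_{k_i})$. For $z_\tau$ this follows from the bound
on $d_i$. For $h_t$ it follows from (\ref{hmove}), (\ref{close}) and Lemma
\ref{flow}. This proves (ii). \qed

\subsection{Proof of Theorem \ref{thD}}

Let $\widehat F$ be a $C^2$ extension, with flow $\widehat\Phi$. The derivative of
$G$ vanishes on $\{u=0\}$. Hence $K\times\{0\}$ is a basic set of $\widehat\Phi$,
with one more stable direction than $K$. It is an attractor if and only if $K$ is.
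In that case its SRB measure is $\nu_K\otimes\delta_0$, by (\ref{pesin}). The map
$(z,\tau)\mapsto\widehat\Phi_\tau(z,1)$ is a diffeomorphism onto $\{u>0\}$. So an
invariant Lebesgue null set meets the slice $\{u=1\}$ in a null set. By Theorem
\ref{thC}(i), the point $(\zeta,1)$ almost surely avoids such a set.

\paragraph{Sets that are not attractors.}
By Theorem \ref{classical}(a), the points whose orbit tends to $K\times\{0\}$ form
an invariant null set. Theorem \ref{thC} gives $\P(L\subset K)\le CT^{-\eta}$ for
every $T$. So this probability is zero.

\paragraph{Part (ii).}
Consider the points in the basin of $K\times\{0\}$ which are not exponentially
asymptotic to a point of $\Gamma\times\{0\}$. They form an invariant null set, by
Theorem \ref{classical}(b). As before, the event that $L\subset K$ and that no
suitable $y$ exists has probability at most $CT^{-\eta}$ for every $T$. For the
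last assertion, take as $\Gamma$ the set of points whose time averages converge to
$\nu_K$, and recall that $\nu_K$ has support $K$.

\paragraph{Part (iii).}
Let $g$ be bounded and Lipschitz on $H$. Condition on $\widehat F$, and let
$\vartheta_0$ be the law of $(\zeta,1)$ restricted to the basin of $K\times\{0\}$.
The measure $\eps^{-1}\int_0^\eps(\widehat\Phi_u)_*\vartheta_0\,du$ is absolutely
continuous, so Theorem \ref{classical}(c) applies to it. For large $\tau$, the
integrals of $g\circ\widehat\Phi_\tau$ against this measure and against
$\vartheta_0$ differ by $O(\eps)$. Letting $\eps\to0$ and removing the
conditioning, we get
$$\E[g(z_\tau);\ z_\tau\to K]\longrightarrow\nu_K(g)\,\P(z_\tau\to K).$$
By Theorem \ref{thC}(ii),
$$\limsup_{t\to\infty}\big|\E[g(h_t);L\subset K]-\nu_K(g)\P(L\subset K)\big|
\le CT^{-\eta}.$$
Let $T\to\infty$.

\paragraph{Attractors have positive probability.}
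Let $y\in K$, so that $\|y\|\le R$. Choose a compact neighbourhood $\mathcal N$ of
$K$ in its basin, and an integer $\theta$ such that $\Phi_\theta(\mathcal N)$ lies
in the interior of $\mathcal N$. Start the discrete model at $y$. For large $T$,
Lemma \ref{flow} shows that on $\Omega_T$ all the points $Z_{k_i}$ lie in
$\mathcal N$. Their accumulation set is invariant under $\Phi_\theta$, so it lies
in $K$. By Proposition \ref{coupling} and (\ref{apt}), the process started at time
$T$ from $(x,y)$ has $L\subset K$ with probability at least $1/2$, for every
$x\in M$.

Now start instead from $(x,h)$. Along a given path of $X$, the two potentials
differ by $T(h-y)/t$. This difference is square integrable in time, so the two laws
of $X$ are equivalent by Girsanov's theorem. It also tends to zero, so the two
limit sets coincide. Hence $L\subset K$ has positive probability from every
$(x,h)$, and the Markov property concludes. \qed

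\section{Appendix: deterministic facts}

\subsection{Entropy along perturbed orbits}

\begin{lemma}\label{entlem}
Assume Hypothesis \ref{hypdom} and let $\eps>0$. There are $\rho>0$ and finitely
many open balls $O_a=B(x_a,\rho)$, $a\in\mathcal A$, centred in $K$ and covering
$K$, with the following property. Write $O=\bigcup O_a$. Let $\Psi_i$ be $C^1$ maps
of $H$ such that $\|\Psi_i-\Phi_\theta\|_{C^1(O)}$ is at most $\rho$ and tends to
$0$. Let $\mathcal D\subset B(x_a,2\rho)$ be an open ball of an affine space
parallel to $E^+_{x_a}$, for some $a$.

Then for Lebesgue almost every $z_0\in\mathcal D$ the following holds. If the
sequence $z_{i+1}=\Psi_i(z_i)$ stays in $O$ and tends to $K$, then every limit point
$\nu'$ of $\frac1k\sum_{i<k}\delta_{z_i}$ is invariant under $\Phi_\theta$, and its
entropy for $\Phi_\theta$ is at least $\nu'(\log J_\theta)-3\eps$.
\end{lemma}

\prf Write $\varphi=\log J_\theta$ and $\varphi_a=\varphi(x_a)$.

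\paragraph{Cones.}
Let $\mathcal C_x$ be the set of $w^-+w^+$, with $w^\pm\in E^\pm_x$ and
$\|w^-\|\le\alpha\|w^+\|$. The operator $D\Phi_\theta(x)$ has a uniformly bounded
inverse, and it halves the aperture of the cone. Choose first $\alpha$ and then
$\rho_1$ small. By continuity and compactness, the following then holds for
$x,x'\in K$. If $\|A-D\Phi_\theta(x)\|\le\rho_1$ and
$\|x'-\Phi_\theta(x)\|\le\rho_1$, then $A$ maps $\mathcal C_x\setminus\{0\}$ into
$\mathcal C_{x'}\setminus\{0\}$. Moreover, $A$ multiplies volume on every $p$-plane
contained in $\mathcal C_x$ by at least $e^{\varphi(x)-\eps}$.

Now choose $\rho$ much smaller than $\rho_1$. Take it also so small that
$|\varphi-\varphi_a|\le\eps$ on $O_a\cap K$, and that
$E^+_x\subset\mathcal C_{x'}$ whenever $\|x-x'\|\le3\rho$.

\paragraph{Volumes.}
For a word $w=(w_0,\dots,w_{k-1})$, let $\mathcal D_w$ be the open set of
$z_0\in\mathcal D$ such that $z_i\in O_{w_i}$ for all $i<k$. Take distinct points
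$z_0,z_0'\in\mathcal D_w$. Since balls are convex,
$z_{i+1}-z'_{i+1}=A_i(z_i-z_i')$, where $A_i$ is an average of $D\Psi_i$ over a
segment in $O_{w_i}$. By induction, $z_i-z'_i$ is a nonzero vector of the cone at
$x_{w_i}$. Tangent planes to the images of $\mathcal D_w$ lie in the same cones.

Consider the map which sends $z_0\in\mathcal D_w$ to the projection of $z_{k-1}$ on
$E^+$ along $E^-$, both taken at $x_{w_{k-1}}$. By the above it is injective, and its
Jacobian is at least $C^{-1}\exp(\sum_{i<k}\varphi_{w_i}-\eps k)$. Its image has
bounded volume. Therefore
\begin{equation}\label{vol}
\mathrm{vol}(\mathcal D_w)\le C\exp\Big(-\sum_{i<k}\varphi_{w_i}+\eps k\Big).
\end{equation}

\paragraph{Coding.}
Let $m\ge1$, and let $q$ be a probability on $\mathcal A^m$ with positive rational
weights. On $O^m$ define
$$c(y_0,\dots,y_{m-1})=\max\Big\{\log q(w)+\sum_{i<m}\varphi_{w_i}:\
y_i\in O_{w_i}\hbox{ for all }i<m\Big\}.$$
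This function is bounded and lower semicontinuous. Write
$c_i=c(z_i,\dots,z_{i+m-1})$, and fix $j<m$.

Suppose that $(z_i)$ stays in $O$ and that $\sum_{i<l}c_{j+im}\ge2\eps lm$. Then
$z_0\in\mathcal D_w$ for a word $w$ made of a prefix of length $j$ followed by $l$
maximising words $w^1,\dots,w^l$. For such a word, (\ref{vol}) gives
$$\mathrm{vol}(\mathcal D_w)\le C_me^{-\eps lm}\prod_iq(w^i).$$
Summing over words, these points $z_0$ have total volume at most
$C_me^{-\eps lm}$. Apply the Borel--Cantelli lemma and average over $j$. For almost
every $z_0$ whose orbit stays in $O$, and simultaneously for all $m$ and $q$, we get
$$\limsup_{k\to\infty}\frac1k\sum_{i<k}c_i\le2\eps m .$$

Suppose in addition that $z_i\to K$, and let $\nu'$ be a limit point of the
empirical measures. Since $z_{i+1}-\Phi_\theta(z_i)\to0$, the measure $\nu'$ is
invariant under $\Phi_\theta$. For the same reason, lower semicontinuity gives
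$$\int c\big(x,\Phi_\theta x,\dots,\Phi_\theta^{m-1}x\big)\,\nu'(dx)\le2\eps m .$$
Take a Borel partition $(P_a)$ of $K$ with $P_a\subset O_a$, and let
$P_w=\bigcap_{i<m}\Phi_\theta^{-i}P_{w_i}$. On $P_w$ the integrand is at least
$\log q(w)+\sum_{i<m}\varphi\circ\Phi_\theta^i-\eps m$. Hence
$$-\sum_w\nu'(P_w)\log q(w)\ge m\big(\nu'(\varphi)-3\eps\big).$$
Let $q(w)\to\nu'(P_w)$ for every $w$, divide by $m$, and let $m\to\infty$. \qed

\subsection{Hyperbolic attractors}\label{sechyp}

We use the following classical results of Sinai, Ruelle and Bowen, see
\cite[Section 5]{bowen} and \cite{fh}. They are elementary when $K$ is an
equilibrium.

\begin{theorem}\label{classical}
Let $K$ be a basic set of a $C^2$ flow in finite dimension.
\begin{description}
\item[(a)] If $K$ is not an attractor, the points whose orbit tends to $K$ form a
Lebesgue null set.
\item[(b)] If $K$ is an attractor, it carries a unique invariant probability
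$\nu_K$ such that
\begin{equation}\label{pesin}
\Ent(\nu_K)=\int\log J^u_1\,d\nu_K ,
\end{equation}
where $J_1^u$ is the unstable Jacobian of the time one map. This is the SRB
measure. It is ergodic and has support $K$. If $\Gamma$ is invariant and
$\nu_K(\Gamma)=1$, then Lebesgue almost every point of the basin of $K$ lies on the
strong stable manifold of a point of $\Gamma$.
\item[(c)] If the attractor $K$ is topologically mixing, the images under the flow
of any absolutely continuous probability on its basin converge weakly to $\nu_K$.
\end{description}
\end{theorem}

The last assertion of (b) combines two standard facts. First, the conditional
measures of $\nu_K$ on local weak unstable manifolds are equivalent to their volume.
So $\Gamma$ has full volume in such a manifold for a dense set of base points.
Second, the strong stable foliation is absolutely continuous. This proves the
assertion in a neighbourhood of $K$, and invariance extends it to the whole basin.

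\end{document}
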